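\documentclass[11pt,reqno,british]{article}
\usepackage[utf8]{inputenc}
\usepackage[sc]{mathpazo}
\usepackage{babel,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\err}{\mathfrak e}
\newcommand{\hook}{\lrcorner\,}
\newcommand{\norm}[1]{\lVert#1\rVert}

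\begin{document}

\begin{center}
  \LARGE\bfseries Compact Spin(7)-manifolds\\ from domain walls
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
  Domain wall solutions of supergravity give explicit, incomplete
  metrics with holonomy \( \Spin(7) \) and three-torus symmetry. We
  resolve a system of such walls to obtain a compact manifold with
  holonomy equal to \( \Spin(7) \). Its metrics collapse to an interval,
  and the domain wall metric on the central neck itself has full
  holonomy. We also show that the half-complete \( \Spin(7) \)-metrics
  over compact hyperk\"ahler four-manifolds admit no completion of
  Tian--Yau type.
\end{abstract}

\section{Introduction}

Explicit metrics with holonomy \( \Spin(7) \) are usually found by
imposing symmetry, whereas the compact examples, first constructed by
Joyce \cite{Joyce,Joyce:book}, have no Killing fields. One would like
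to know whether the symmetric metrics nevertheless occur inside compact
manifolds. Madsen \cite{Madsen} described \( T^3 \)-invariant
\( \Spin(7) \)-metrics by a flow of symplectic triples on a
four-manifold. His hyperk\"ahler solutions include the domain wall of
Gibbons, L\"u, Pope and Stelle \cite{GLPS}. They are governed by affine
functions of the multi-moment map and are singular where one of these
vanishes. In physics one takes the functions to be piecewise affine and
regards the kinks as walls.

In dimension four, Hein, Sun, Viaclovsky and Zhang \cite{HSVZ} resolved
such walls and obtained K3 surfaces collapsing to an interval, with
Tian--Yau spaces \cite{TY} at the ends. See \cite{SZ} for Calabi--Yau
degenerations and \cite{Li} for a formal picture in the \( G_2 \) case.
Chaemjumrus and Hull \cite{CH} enlarged the family of \cite{GLPS} and
predicted that these metrics occur as necks in compact manifolds of
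special holonomy, closed off by caps of Tian--Yau type; see also
\cite{Fowdar}. Collapsing \( \Spin(7) \)-metrics on non-trivial torus
bundles have been constructed in the non-compact setting
\cite{Foscolo:Spin7,Cavalleri}, following \cite{FHN}, but to our
knowledge the \( \Spin(7) \) case of the prediction has remained open.

We prove that such necks do occur. Theorem~\ref{thm:main} gives a
smooth, compact, simply-connected eight-manifold with metrics of
holonomy equal to \( \Spin(7) \) that collapse to an interval. Outside
small regions they are modelled on a piecewise affine solution of
Madsen's flow, divided by a finite group. On the middle part of the
interval the model is a metric of full holonomy, invariant under a
non-abelian nilpotent group. In the other direction,
Theorem~\ref{thm:nocap} shows that the expected caps do not exist. No
complete \( \Spin(7) \)-manifold is asymptotic to the
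\( \Spin(7) \)-metric of \cite{GLPS}, or to any of Madsen's
half-complete metrics with compact base and curvature of rank at least
two.

We therefore close the ends by reflections, and resolve the walls by
families of Taub--NUT and Atiyah--Hitchin spaces. In dimension four
this idea is due to Sen \cite{Sen} and was carried out by Foscolo
\cite{Foscolo:K3} and Schroers and Singer \cite{SS}. Two difficulties
arise in dimension eight. The reflections generate \( -1\in\Spin(7) \),
and the walls must be arranged so that no isolated singularity
\( \bR^8/{\pm1} \) appears. Moreover, our approximate solution has too
much torsion for Joyce's existence theorem. We keep Joyce's equation,
but replace his \( L^2 \) norm by a Morrey norm, so that in effect only
the \( L^2 \) norm transverse to the bubbling locus has to be small.

Section~\ref{sec:walls} introduces the domain wall metrics and proves
the obstruction. The analysis is in section~\ref{sec:analysis}. In
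section~\ref{sec:system} we describe the system of walls, and in
section~\ref{sec:resolve} we resolve it. The last section specifies a
family of necks that is realised and notes what remains open.

\section{Domain walls via three-torus symmetry}
\label{sec:walls}

Let \( x_0,\dots,x_3 \) be coordinates on \( T^4=\bR^4/\bZ^4 \), and
let \( (ijk) \) denote a cyclic permutation of \( (123) \). We call the
pairs \( 0i \) and \( jk \) the \emph{edges of colour} \( i \). For an
edge \( e=mn \) we write \( dx_e=dx_m\wedge dx_n \), and \( E_e \) for
the two-torus with coordinates \( x_m,x_n \).

Consider a \( T^3 \)-bundle over an open set of \( T^4\times\bR \), with
connection \( \theta=(\theta_1,\theta_2,\theta_3) \) and curvature
\( F=d\theta \). For basic forms \( \sigma_i,\gamma_i,\mu \), the
four-form
\begin{equation}
  \label{eq:Phi}
  dt\wedge\theta_3\wedge\theta_2\wedge\theta_1
  -\sum_i\theta_j\wedge\theta_k\wedge\sigma_i
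  +\sum_i\theta_i\wedge\gamma_i+\mu
\end{equation}
is closed precisely when
\begin{equation}
  \label{eq:closed}
  d\sigma_i=dt\wedge F_i,\qquad
  d\gamma_i=F_j\wedge\sigma_k-F_k\wedge\sigma_j,\qquad
  d\mu=-\sum_iF_i\wedge\gamma_i.
\end{equation}
Given six functions \( V_e \), put \( S_i=V_{0i}V_{jk} \) and let
\( \Phi(V,\theta) \) be the form \eqref{eq:Phi} with
\begin{equation*}
  \sigma_i=V_{0i}\,dx_{0i}+V_{jk}\,dx_{jk},\qquad
  \gamma_i=-S_jS_k\,dt\wedge\sigma_i,\qquad
  \mu=S_1S_2S_3\,dx_{0123}.
\end{equation*}
Where the \( V_e \) are positive this is the \( \Spin(7) \)-form of
\cite[\S2]{Madsen}, with multi-moment map \( t \) up to sign. It is the
standard form in the orthonormal coframe
\begin{equation}
  \label{eq:coframe}
  e^t=(S_1S_2S_3)^{1/2}dt,\qquad
  e^m=\Bigl(\prod_{e\ni m}V_e\Bigr)^{1/2}dx_m,\qquad
  f^i=S_i^{-1/2}\theta_i.
\end{equation}
If each \( V_e \) is an affine function of \( t \) and
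\( F_i=\partial_t\sigma_i \), then \eqref{eq:closed} holds. We call
these torsion-free structures \emph{domain wall structures},
cf.~\cite{GLPS,CH}. The universal cover is \( N\times J \), where
\( J \) is an interval and \( N \) is a nilpotent group acting by
symmetries.

\begin{proposition}
  \label{prop:hol}
  If \( V_{23},V_{31},V_{12},V_{02} \) are non-constant and
  \( V_{01},V_{03} \) are constant, then the domain wall metric has
  restricted holonomy \( \Spin(7) \).
\end{proposition}
\begin{proof}
  By the theorems of de Rham, Berger and Wang \cite{Wang}, it suffices
  to show that the parallel spinors on \( N\times J \) form a line. The
  group \( N \) acts orthogonally on them, so its commutator subgroup
  acts trivially. Since the \( F_i \) are linearly independent, the
  generators \( U_i \) of the torus action belong to the derived
  algebra. Hence Clifford multiplication by \( dU_i^\flat \) kills every
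  parallel spinor.

  By \eqref{eq:coframe}, \( dU_i^\flat=d(S_i^{-1}\theta_i) \) is a
  positive multiple of \( \sum(V_e'/V_e)X_e \), summed over the edges of
  colour \( i \), where \( X_{mn}=e^m\wedge e^n-e^t\wedge f^i \). The
  weights of \( pX_{31}+qX_{02} \) on spinors are proportional to
  \( \pm p\pm q\pm(p+q) \). So when \( pq(p+q)\ne0 \), its kernel is the
  common kernel of \( X_{31} \) and \( X_{02} \). At a generic point a
  parallel spinor is therefore killed by
  \( X_{23},X_{31},X_{12},X_{02} \), and is fixed by the four elements
  \( \exp(\pi X_e)\in\Spin(7) \).

  The element \( \exp(\pi X_{mn}) \) changes the signs of
  \( e^m,e^n,e^t,f^i \). The group generated by the four elements acts
  on the eight coframe vectors by distinct non-trivial characters, so it
  fixes no non-zero one-form or two-form. As the spinor module is
  \( \bR\oplus\Lambda^2_7\oplus\Lambda^1 \), the claim follows.
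\end{proof}

Next recall the examples of \cite[Example 4.2]{Madsen}. Let \( M \) be
a compact hyperk\"ahler four-manifold with triple \( \omega \), and let
\( \mathcal X\to M \) be a \( T^3 \)-bundle with curvature
\( \omega A \), where \( A \) is symmetric and positive semi-definite.
After a rotation, \( A=\diag(a_1,a_2,a_3) \) with
\( a_1\ge a_2\ge a_3\ge0 \). Put \( h=\det(1+tA) \). Then
\( \mathcal X\times[0,\infty) \) has a torsion-free structure
\( \Phi_A \) with metric
\begin{equation*}
  h^2dt^2+h\,g_M+\sum_i(1+a_it)^{-2}\theta_i^2,
\end{equation*}
complete as \( t\to\infty \). The \( \Spin(7) \)-metric of \cite{GLPS}
has \( M=T^4 \) and \( A \) scalar. The slice \( \mathcal X_t \) has
mean curvature \( H=\alpha_1+\alpha_2+\alpha_3 \), where
\( \alpha_i=a_i/(h(1+a_it)) \). For large \( t \), the function
\( H^{-1} \) is comparable to the distance \( r \) from
\( \mathcal X_0 \).

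\begin{theorem}
  \label{thm:nocap}
  Suppose \( \rank A\ge2 \). There is \( \delta>0 \) such that, for all
  \( t>0 \), no compact torsion-free \( \Spin(7) \)-manifold
  \( (\Omega,\Phi) \) with boundary \( \mathcal X_t \) and collar
  \( \mathcal X\times(t',t] \) satisfies
  \begin{equation*}
    |\Phi-\Phi_A|+H^{-1}|\nabla(\Phi-\Phi_A)|\le\delta
    \quad\text{along }\mathcal X_t.
  \end{equation*}
  In particular, no complete torsion-free \( \Spin(7) \)-manifold has an
  end on which \( |\Phi-\Phi_A|+r|\nabla(\Phi-\Phi_A)|\to0 \).
\end{theorem}
\begin{proof}
  We use the inequality of Hijazi, Montiel and Zhang \cite{HMZ}: if a
  compact spin manifold has non-negative scalar curvature and its
  boundary has mean curvature (the trace) at least \( H_0>0 \), then
  every eigenvalue of the boundary Dirac operator \( D_\partial \) has
  modulus at least \( H_0/2 \).

  Let \( \Psi \) be the parallel spinor and put
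  \( \varphi=U_1\cdot\Psi \). First take \( \Phi=\Phi_A \). Since
  \( U_1 \) preserves \( \Phi_A \), we have
  \( dU_1^\flat\cdot\Psi=0 \), so \( \varphi \) is harmonic. For the
  outward unit normal \( n \) we have \( \nabla_nU_1=-\alpha_1U_1 \).
  Hence, up to sign,
  \begin{equation*}
    D_\partial\varphi=\tfrac12H\varphi+\nabla_n\varphi
    =\tfrac12(\alpha_2+\alpha_3-\alpha_1)\varphi .
  \end{equation*}
  As \( a_1,a_2>0 \), there is \( c<1 \), independent of \( t \), with
  \( |\alpha_2+\alpha_3-\alpha_1|\le cH \).

  For general \( \Phi \) we still have
  \( \nabla\varphi=(\nabla U_1)\cdot\Psi \), and
  \( |\nabla U_1|\le CH|U_1| \). It follows that
  \( |D_\partial\varphi|\le\frac12(c+C\delta)H|\varphi| \), while the
  mean curvature is at least \( (1-C\delta)H \). For small \( \delta \)
  this contradicts the inequality.

  A complete manifold with such an end is not a cylinder, so it has only
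  one end by the Cheeger--Gromoll theorem. Large slices then bound
  compact regions, and the first assertion applies.
\end{proof}

\begin{remark}
  The rank condition is needed. The product of a flat two-torus with the
  Tian--Yau metric on the complement of a smooth anticanonical K3
  surface in a Fano threefold has an end with \( \rank A=1 \).
\end{remark}

\section{Deformation via a Morrey estimate}
\label{sec:analysis}

Fix a dimension \( n\in\{4,8\} \), a sign \( \pm \), and constants
\( 0<\lambda<d \) and \( K\ge1 \). We work with forms of degree
\( n/2 \).

\begin{definition}
  A \emph{model} is a complete oriented Riemannian \( n \)-manifold
  \( Z \) with a base point \( z \), such that every closed form
  \( u=\pm{*u} \) on a ball \( B(z,R) \) satisfies
  \begin{equation*}
    \int_{B(z,r)}|u|^2\le K(r/R)^d\int_{B(z,R)}|u|^2
    \qquad\text{for }1\le r\le R.
  \end{equation*}
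\end{definition}

\begin{lemma}
  \label{lem:models}
  \textup{(i)} Every complete oriented product \( \bR^d\times Z' \) is a
  model, for either sign, with \( K \) depending only on \( d \).

  \textup{(ii)} A complete hyperk\"ahler four-manifold of cubic volume
  growth is a model for the sign \( + \) and any \( d\le3 \), with
  \( K \) uniform for \( z \) in a compact set.
\end{lemma}
\begin{proof}
  We may assume \( r\le R/2 \). For (i) we use finite propagation speed,
  as in \cite{CGT}. Let \( D=d+d^* \), and choose an even Schwartz
  function \( f \) with \( f(0)=1 \) and \( \hat f \) supported in
  \( (-\frac12,\frac12) \). Extend \( u \) by zero. Since \( Du=0 \) on
  \( B(z,R) \), we have \( f(RD)u=u \) on \( B(z,R/2) \).

  After Fourier transform in \( \bR^d \), we have
  \( D^2=|\xi|^2+\Delta_{Z'} \) with \( \Delta_{Z'}\ge0 \). So at
  frequency \( \xi \), the operator \( f(RD) \) has norm at most
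  \( C(1+R|\xi|)^{-d} \) on \( L^2(Z') \). The Cauchy--Schwarz
  inequality gives
  \begin{equation*}
    \sup_{x\in\bR^d}\int_{\{x\}\times Z'}|f(RD)u|^2\le CR^{-d}\int|u|^2 .
  \end{equation*}
  Now integrate over a ball of radius \( r \) in \( \bR^d \).

  In (ii), the coefficients of \( u \) in the parallel frame of
  \( \Lambda^2_+ \) are harmonic. The mean value inequality for
  non-negative Ricci curvature \cite{LS} bounds \( |u|^2 \) on
  \( B(z,R/2) \) by a multiple of its average on \( B(z,R) \).
\end{proof}

\begin{definition}
  \label{def:control}
  A compact oriented Riemannian \( n \)-orbifold \( Y \) is
  \emph{\( \delta \)-controlled} if there are a number \( L\ge1 \), a
  set \( Y_*\subset Y \) and a function \( \varrho\colon Y\to[1/K,L] \)
  with the following properties. All maps are required to be orbifold
  charts locally.
  \begin{enumerate}
  \item Each \( y \) is the image of the centre under a map from the
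    Euclidean ball of radius \( \varrho(y) \) that is at most
    \( K\varrho(y)^{n-\lambda} \)-to-one. After rescaling the ball to
    unit size, the metric and its inverse are bounded by \( K \) in
    \( C^{1,1/2} \). On the image, \( \varrho \) varies by a factor at
    most \( K \).
  \item For each \( y \), either \( \varrho(y)\ge L/K \) or
    \( \dist(y,Y_*)\le K\varrho(y) \).
  \item Each \( y\in Y_* \) is the image of \( z \) under an
    orientation-preserving map from the ball \( B(z,L) \) in a model.
    This map is at most \( K \)-to-one and distorts the metric by a
    factor at most \( 1+\delta \).
  \end{enumerate}
\end{definition}

On such a space put
\begin{equation*}
  \norm\beta_M^2=L^{-\lambda}\int_Y|\beta|^2
  +\sup_{y\in Y_*,\ r\ge1}r^{-\lambda}\int_{B(y,r)}|\beta|^2 .
\end{equation*}
Let \( [\beta]_y \) be the \( C^{1,1/2} \) norm of the coefficients of
\( \beta \) in the chart at \( y \), with derivatives scaled by
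\( \varrho(y) \). Set \( \norm\beta=\norm\beta_M+\sup_y[\beta]_y \).

On any complete oriented Riemannian orbifold, let \( \Pi \) be the
\( L^2 \) projection onto the orthogonal complement of the closed forms,
and put \( T=(1\pm{*})\Pi \). Since \( {*}\Pi\beta \) is closed,
\begin{equation}
  \label{eq:T}
  {*}T\beta=\pm T\beta,\qquad dT\beta=d\beta,\qquad
  \norm{T\beta}_{L^2}\le2\norm\beta_{L^2}.
\end{equation}

\begin{proposition}
  \label{prop:linear}
  There are \( \delta,C>0 \), depending only on \( n,d,\lambda,K \),
  such that \( \norm{T\beta}\le C\norm\beta \) on every
  \( \delta \)-controlled orbifold.
\end{proposition}
\begin{proof}
  We use Campanato's iteration. Put \( \eta=T\beta \), fix
  \( y\in Y_* \), and pull back to the model. Write
  \( \eta=\eta_0+\eta_1 \), where \( \eta_0 \) is the \( \pm \)-part for
  the model metric, so that \( |\eta_1|\le C\delta|\eta| \). For
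  \( R\le L \), let \( \beta_R \) be \( \beta-\eta_1 \) on \( B(z,R) \)
  and zero elsewhere. If \( T_Z \) is the operator of the model, then
  \( \eta_0-T_Z\beta_R \) is closed on \( B(z,R) \) and has duality
  \( \pm \). Thus \( m(r)=\int_{B(z,r)}|\eta|^2 \) satisfies
  \begin{equation*}
    m(r)\le C\bigl((r/R)^d+\delta^2\bigr)m(R)+CR^\lambda\norm\beta_M^2,
    \qquad 1\le r\le R\le L.
  \end{equation*}
  Choose \( q<1 \) and then \( \delta \) with
  \( C(q^d+\delta^2)\le\frac12q^\lambda \). Iterate with \( r=qR \),
  starting from \( R=L \), where \eqref{eq:T} applies. This gives
  \( m(r)\le Cr^\lambda\norm\beta_M^2 \), and hence
  \( \norm\eta_M\le C\norm\beta_M \).

  By (i) and (ii) of Definition~\ref{def:control}, the average of
  \( |\eta|^2 \) over any chart is at most \( C\norm\eta_M^2 \). The
  interior Schauder estimate for \( d\eta=d\beta \),
  \( d{*}\eta=\pm d\beta \) now bounds \( \sup_y[\eta]_y \).
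\end{proof}

\begin{proposition}
  \label{prop:deform}
  Take \( n=8 \) and the sign \( - \). There are \( \delta,C>0 \),
  depending only on \( d,\lambda,K \), with the following property. Let
  \( \Phi \) be a \( \Spin(7) \)-structure with \( \delta \)-controlled
  metric and \( \sup_y[\Phi]_y\le K \). Let \( \psi \) be a smooth
  four-form with \( d(\Phi+\psi)=0 \) and \( \norm\psi\le\delta \). Then
  there is a torsion-free structure \( \Phi' \) with
  \( \norm{\Phi'-\Phi}\le C\norm\psi \). On the inner half of the chart
  at \( y \),
  \begin{equation}
    \label{eq:local}
    |\Phi'-\Phi|^2\le C[\psi]_y^2
    +C\cdot\bigl(\text{average of }|\Phi'-\Phi|^2\text{ over the chart}\bigr).
  \end{equation}
\end{proposition}
\begin{proof}
  Each anti-self-dual four-form \( \eta \) is the infinitesimal action
  on \( \Phi \) of a unique traceless symmetric endomorphism \( a \).
  Write \( \Phi'=\exp(a)^*\Phi=\Phi+\eta+\mathcal N(\eta) \). As in
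  \cite{Joyce}, this structure is torsion-free when
  \begin{equation}
    \label{eq:Joyce}
    d\eta=d(\psi-\mathcal N(\eta)).
  \end{equation}
  The map \( \mathcal N \) is pointwise and vanishes to second order at
  zero. So for small arguments
  \( \norm{\mathcal N(\eta)-\mathcal N(\eta')}\le
  C(\norm\eta+\norm{\eta'})\norm{\eta-\eta'} \). By
  Proposition~\ref{prop:linear}, the map
  \( \eta\mapsto T(\psi-\mathcal N(\eta)) \) is a contraction on a ball
  of radius \( C\norm\psi \). Its fixed point solves \eqref{eq:Joyce}.

  Now write \( \mathcal N(\eta)=\mathcal A\eta \), with \( \mathcal A \)
  small in \( C^{1,1/2} \). On anti-self-dual forms the operator
  \( d\circ(1+\mathcal A) \) has injective symbol. Interior regularity
  gives smoothness of \( \eta \) and the estimate \eqref{eq:local}.
\end{proof}

We shall also need to resolve \( A_1 \) singularities. The next result
is the \( \Spin(7) \) counterpart of the construction of Joyce and
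Karigiannis \cite{JK}; see also Majewski \cite{Majewski}. We include a
proof, since it is short with the above estimate.

\begin{proposition}
  \label{prop:A1}
  Let \( (Y_0,\Phi) \) be a compact torsion-free
  \( \Spin(7) \)-orbifold whose singularities are of type
  \( \bR^4\times\bR^4/{\pm1} \), along a four-manifold \( \Sigma \)
  oriented by \( \Phi \). Suppose \( \Sigma \) has a nowhere vanishing
  closed self-dual two-form \( \zeta \). Then a resolution \( Y \) of
  \( Y_0 \) by Eguchi--Hanson spaces has torsion-free structures
  \( \Phi_\tau \) for small \( \tau>0 \). As \( \tau\to0 \) they
  converge to \( \Phi \) in the Gromov--Hausdorff sense, and in
  \( C^1 \) on compact sets disjoint from \( \Sigma \).
\end{proposition}
\begin{proof}
  Along \( \Sigma \) the form \( \Phi \) equals
  \( \Phi_0=\vol_\Sigma+\vol_\nu-\sum e_i\wedge\omega_i \), where
  \( e_i \) and \( \omega_i \) are corresponding standard self-dual
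  triples on \( T\Sigma \) and on the normal space \( \nu \). Arrange
  that \( \zeta=we_1 \) with \( w>0 \). Choose a metric connection on
  \( \nu \) preserving \( \omega_1 \), and use it to extend \( \Phi_0 \)
  to a tubular neighbourhood. Let \( r \) be the radius and
  \( \mathcal R \) the Euler field. Then \( \Phi=\Phi_0+O(r) \), and
  radial integration gives \( \Phi=\vol_\Sigma+d(\Xi_0+\Xi_1) \) with
  \begin{equation*}
    \Xi_0=\tfrac14\mathcal R\hook\vol_\nu
    -\tfrac12\sum e_i\wedge(\mathcal R\hook\omega_i),\qquad\Xi_1=O(r^2).
  \end{equation*}

  Let \( Y \) be the fibrewise blow-up for the complex structure of
  \( \omega_1 \). Put
  \( \vartheta=\mathcal R\hook\omega_1/(2r^2) \) and
  \( u=(r^4+\tau^4w^2)^{1/2} \). On each fibre
  \( (d(u\vartheta),\omega_2,\omega_3) \) is an Eguchi--Hanson triple
  with volume form \( \vol_\nu \). Substituting it in \( \Phi_0 \) gives
  a \( \Spin(7) \)-form \( \Phi_{\rm EH} \). Let \( \chi \) be a cut-off
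  function, equal to \( 1 \) on \( [0,1] \) and supported in
  \( [0,2] \). For a small fixed \( r_0 \) define the closed form
  \begin{equation*}
    \widehat\Phi=\Phi-d\bigl(\chi(r/\tau)\,\Xi_1\bigr)
    -d\bigl(\chi(r/r_0)(u-r^2)\,e_1\wedge\vartheta\bigr).
  \end{equation*}
  Near the exceptional set this is \( \vol_\Sigma+d\Xi_0 \), with the
  term \( r^2e_1\wedge\vartheta \) replaced by
  \( \tau^2\zeta\wedge\vartheta+(u-\tau^2w)e_1\wedge\vartheta \). The
  second summand and the other terms of \( \Xi_0 \) are smooth on
  \( Y \). So is
  \( d(\zeta\wedge\vartheta)=\zeta\wedge d\vartheta \), because
  \( \zeta \) is closed. Thus \( \widehat\Phi \) is smooth.

  Separating vertical from horizontal derivatives, we find
  \( \widehat\Phi=\Phi_{\rm EH}+O(\tau) \) for \( r\le2\tau \), and
  \( \widehat\Phi=\Phi+(\Phi_{\rm EH}-\Phi_0)+O(\tau^4r^{-3}) \) for
  \( r\ge2\tau \). Write \( \Phi=b^*\Phi_0 \) with a bundle automorphism
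  \( b=1+O(r) \). Since \( \Phi_{\rm EH}-\Phi_0=O(\tau^4r^{-4}) \), the
  second expression is \( b^*\Phi_{\rm EH}+O(\tau^4r^{-3}) \). So
  \( \widehat\Phi \) differs from a \( \Spin(7) \)-form by
  \( \psi=O(\tau(1+r/\tau)^{-3}) \), where each derivative costs a
  factor \( (\tau+r)^{-1} \).

  Multiply the metric by \( \tau^{-2} \). Take \( Y_* \) to be the
  exceptional set, \( L=c/\tau \) with \( c \) small, and \( \varrho \)
  comparable to \( \min(L,1+r/\tau) \). The models are products of
  \( \bR^4 \) with Eguchi--Hanson spaces, so we may take \( d=4 \) and
  \( \lambda=3 \). The integral of \( |\psi|^2 \) is \( O(\tau^2R^4) \)
  over balls of radius \( R \) centred on \( Y_* \), and
  \( O(\tau^{-2}) \) over \( Y \). Hence \( \norm\psi=O(\tau^{1/2}) \),
  and Proposition~\ref{prop:deform} applies.
\end{proof}

\section{A system of walls}
\label{sec:system}

Fix \( 0<s_{12}<s_{02}<s_{31}<s_{23}<1 \). We call these four numbers
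the \emph{interior walls}, \( 0 \) and \( 1 \) the \emph{end walls}, and
the intervals between them \emph{chambers}. Let \( V_{01}=V_{03}=1 \),
and let the other \( V_e \) be positive continuous functions on
\( [0,1] \) with
\begin{equation}
  \label{eq:slopes}
  V_e'=8\ \text{ on }(0,s_e)\ \text{ for }e=23,31,\qquad
  V_e'=-2\ \text{ on }(s_e,1)\ \text{ for }e=12,02,
\end{equation}
and \( V_e'=0 \) elsewhere. Extend them evenly across the end walls.

We put \( s=\ep t \) and give each \( \theta_i \) period \( \ep \). The
equation \( F_i=\partial_t\sigma_i \) then says that, over a chamber,
the \( i \)th circle bundle is \( P_{0i}\otimes P_{jk} \), where
\( P_e\to E_e \) has constant curvature and degree \( V_e' \).

\subsection*{The torus bundle}

Define involutions of \( T^4\times\bR \) by
\begin{align*}
  \kappa(x,s)&=(-x_0,-x_1,x_2,x_3,s),&
  \xi(x,s)&=(x_0,\tfrac12-x_1,-x_2,x_3+\tfrac12,s),\\
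  \iota_0(x,s)&=(x_0,x_1,-x_2,-x_3,-s),&
  \iota_1(x,s)&=(x_0,-x_1,-x_2,x_3,2-s).
\end{align*}
Put \( \Gamma=\langle\kappa,\xi\rangle\cong\bZ_2^2 \) and
\( \Gamma_p=\langle\Gamma,\iota_p\rangle\cong\bZ_2^3 \) for
\( p=0,1 \). Our lifts to \( P_e \) will reverse the circle exactly when
they reverse the orientation of \( E_e\times\bR \). With this rule they
preserve \eqref{eq:Phi}. On a trivial bundle we use the standard lift,
which is the identity or complex conjugation on the circle.

The edges \( 23,31 \) are attached to the end \( p=0 \), and
\( 12,02 \) to the end \( p=1 \). Each has a reflection, a finite set
\( C_e\subset E_e \), a charge \( k \) and a meromorphic function
\( f_e \):
\begin{equation*}
  \begin{array}{c|c|l|c|c}
    e&\text{reflection}&\hfil C_e&k&f_e\\ \hline
    23&\iota_0&x_2,x_3\in\{0,\frac12\}&-4&(\wp-c)^{-2}\\[2pt]
    31&\iota_0\xi&x_3,x_1\in\{\frac14,\frac34\}&-4&(\wp-c)^{-2}\\[2pt]
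    12&\iota_1&x_1\in\{0,\frac12\},\ x_2=0&-2&(c-\wp)^{-1}\\[2pt]
    02&\iota_1\kappa&x_0\in\{0,\frac12\},\ x_2=\frac12&-2&(c-\wp)^{-1}
  \end{array}
\end{equation*}
Here \( E_e \) has the rectangular conformal structure given by
\eqref{eq:coframe} at the end \( p \). The set \( C_e \) lifts to a
coset of a rectangular lattice, and \( \wp \) is the Weierstrass
function with poles on this coset. The real axis runs along the first
coordinate of \( e \). In the first two rows \( c \) is a large real
number. In the last two it is the value of \( \wp \) at the centre of a
period rectangle.

Let \( D_e \) be the set \( \{\wp=c\} \). It has eight points in the
first two rows and two in the others, and \( f_e \) has divisor
\( |k|C_e-2D_e \). Modulo the periods of \( \wp \),the group \( \Gamma_p \) acts by \( z\mapsto\pm z,\pm\bar z \). So it
preserves \( C_e \) and \( D_e \), and it preserves or conjugates
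\( f_e \) according as it acts holomorphically or not. For \( e\ne23 \),
no point of \( D_e \) is fixed by \( \kappa \).

Give \( \mathcal L=\mathcal O(D_e) \) its Chern connection of constant
curvature, and the action of \( \Gamma_p \) that fixes the canonical
section. We build \( P_e \) from \( \mathcal L \) where \( V_e'>0 \),
from \( \mathcal L^{-1} \) where \( V_e'<0 \), and from the trivial
bundle where \( V_e'=0 \). At \( s=s_e \) we glue by the phase of the
canonical section, away from \( D_e \). At \( s=p \) we glue by the
phase of the section of \( \mathcal L^2 \) determined by \( f_e \), away
from \( C_e \). The result is a circle bundle over a punctured
neighbourhood of \( E_e\times[0,1] \). Its punctures have charge
\( k=1 \) at \( D_e\times\{s_e\} \) and the tabulated charge at
\( C_e\times\{p\} \). Their preimages in \( T^4\times\bR \) are pairwise
disjoint two-tori, the \emph{singular tori}.

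The group \( \Gamma \) acts on \( P_e \). Near \( s=p \) so does
\( \Gamma_p \), its other elements exchanging \( \mathcal L \) and
\( \mathcal L^{-1}=\overline{\mathcal L} \); this respects the gluing
by the invariance of \( f_e \). Near the opposite end \( P_e \) is
trivial, and we use the standard lifts. Let \( Y^\circ \) be the
quotient of the resulting \( T^3 \)-bundle by \( \Gamma \), and by
\( \Gamma_p \) near \( s=p \).

\begin{proposition}
  \label{prop:isotropy}
  The only non-trivial isotropy group of \( Y^\circ \) is
  \( \langle\kappa\rangle \), and the singularities are of type
  \( \bR^4\times\bR^4/{\pm1} \).
\end{proposition}
\begin{proof}
  The elements \( \xi,\kappa\xi,\iota_1\xi,\iota_1\kappa\xi \) translate
  \( x_3 \), and \( \iota_0\kappa\xi \) translates \( x_1 \). The fixed
  points of \( \iota_0,\iota_0\xi \) and \( \iota_0\kappa \) in the base
  lie on singular tori. Those of \( \iota_1 \) with \( x_2=0 \), and of
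  \( \iota_1\kappa \) with \( x_2=\frac12 \), do so as well.

  An element that reverses \( t \) and is antiholomorphic on \( E_e \)
  acts on the fibre of \( P_e \) over a fixed point as multiplication by
  the gluing function, that is, by the sign of \( f_e \). For
  \( e=12,02 \) we have \( \wp>c \) on the horizontal circle through
  \( C_e \), and \( \wp\le c \) on the opposite one. So \( \iota_1 \)
  rotates the second circle through half a turn over \( x_2=\frac12 \),
  and \( \iota_1\kappa \) does the same to the third circle over
  \( x_2=0 \). Both therefore act freely. Finally, \( \kappa \) changes
  the signs of exactly \( dx_0,dx_1,\theta_2,\theta_3 \).
\end{proof}

The same sign rule shows that, over its own singular tori, each
reflection in the table acts trivially on the circles of the other two
colours.

\subsection*{The cores}

For \( k\in\{1,-2,-4\} \), consider the Gibbons--Hawking space with
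circles of period \( \ell \) and potential
\begin{equation}
  \label{eq:GH}
  1+\frac{k\ell}{4\pi\rho},\qquad\rho=|y|,\quad y\in\bR^3,
\end{equation}
over the complement of a ball. For \( k<0 \), divide by an involution
that covers \( -1 \) and reverses the circles. There is a complete
hyperk\"ahler manifold \( M_k \) with this end
\cite{AH,Foscolo:K3,SS}:
\begin{enumerate}
\item \( M_1\cong\bR^4 \) is Taub--NUT space, and agrees exactly with
  the model.
\item \( M_{-4} \) is the Atiyah--Hitchin moduli space of centred
  two-monopoles, and \( M_{-2} \) is its double cover. Their
  hyperk\"ahler triples approach that of the model exponentially, with
  all derivatives and \( \SO(3) \)-equivariantly.
\end{enumerate}
We have \( M_{-2}=\SO(3)\times_{\SO(2)}\bR^2 \), where \( \SO(2) \) acts
with weight two. Its end consists of pairs \( (\pm y,u) \) with \( u \)
a unit vector orthogonal to \( y \), and the deck transformation is the
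half-turn \( u\mapsto-u \). A rotation through \( \pi \) acts by a
half-turn on the circles over its axis. Its fixed set in \( M_{-2} \)
consists of two of the fibres \( \bR^2 \).

Let \( C \) be a singular torus, with edge \( e \) of colour \( i \) and
charge \( k \). The circles of the other two colours restrict to a flat
\( T^2 \)-bundle \( B\to C \). The other edge of colour \( i \) gives a
circle bundle \( Q\to C \), which is trivial when \( k<0 \). Near
\( C \) we fill in \( Y^\circ \) with the \emph{core}
\( Q\times_{S^1}M_1 \), pulled back to \( B \), if \( k=1 \). If
\( k<0 \) we use \( B\times M_k \), with the reflection in the table
playing the part of the involution.

The stabiliser of \( C \) acts on the core. For \( k=1 \) all symmetries
of the end extend. The same holds for \( k=-2 \), where they are
generated by \( \SO(3) \) and the half-turn. For \( k=-4 \) the
stabiliser modulo the reflection is trivial if \( e=31 \). If
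\( e=23 \) it is generated by \( \kappa \), acting trivially on
\( M_{-4} \) and as \( -1 \) on \( B \).

We obtain a compact orbifold \( Y_0 \). Since \( \xi \) and
\( \kappa\xi \) translate \( x_3 \), its singular set is the fixed
four-manifold \( \Sigma \) of \( \kappa \), and all singularities are of
type \( \bR^4\times\bR^4/{\pm1} \). The set \( \Sigma \) meets the cores
in just two ways. In those of the edge \( 23 \) it consists of fibres
\( M_k \). In those of charge \( -2 \), the proof of
Proposition~\ref{prop:isotropy} identifies the action of \( \kappa \) on
\( M_{-2} \) with a rotation through \( \pi \). There \( \Sigma \)
consists of products of a plane with a two-torus.

\section{Resolution via gluing}
\label{sec:resolve}

Let \( \rho \) be the distance in \( T^4\times\bR \) to the singular
tori, smoothly truncated at a small constant. We write \( O(f) \) for a
tensor whose \( j \)th derivative is bounded by \( C_jf\rho^{-j} \) for
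all \( j \), uniformly in \( \ep \). On \( Y_0 \) we take \( \rho \)
comparable to \( \ep \) in the inner parts of the cores.

When working near a wall, we translate it to \( t=0 \). We also multiply
\( t,x_m,\theta_i \) by constants so that every \( V_e \) equals \( 1 \)
there; this is possible by \eqref{eq:coframe}. The two adjacent chambers
are continued affinely to \( t=\pm\infty \). The letter \( c \) now
denotes small positive constants.

\begin{lemma}
  \label{lem:Poincare}
  Let \( \mathcal E=O(\rho^{-2}e^{-c|t|}) \) be a form on
  \( T^4\times\bR \) that is closed as a current. Suppose
  \( \int\mathcal E\wedge\alpha=0 \) for all constant forms \( \alpha \)
  on \( T^4 \). Then \( \mathcal E \) has a primitive that is
  \( O(\rho^{-1}e^{-c'|t|}) \), with \( c'>0 \).
\end{lemma}
\begin{proof}
  Let \( G \) be the Newton kernel of \( \bR^5 \), cut off near the
  origin. Then \( \mathcal E-dd^*(G*\mathcal E) \) is a mollification of
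  \( \mathcal E \). Splitting the convolution at distance \( \rho/2 \)
  gives \( d^*(G*\mathcal E)=O(\rho^{-1}e^{-c|t|}) \).

  We may therefore assume that \( \mathcal E \) is smooth. Its average
  over \( T^4 \) is \( dt\wedge b(t) \) with \( \int b\,dt=0 \), and we
  integrate this in \( t \). To the remaining Fourier modes we apply
  \( d^*\Delta^{-1} \).
\end{proof}

Put \( \err=\ep^2\rho^{-1}e^{-c|t|}+\ep^{5/2} \), with \( t \) measured
from the nearest wall.

\begin{proposition}
  \label{prop:approx}
  For small \( \ep \), the orbifold \( Y_0 \) has a
  \( \Spin(7) \)-structure \( \Phi \) and a four-form \( \psi=O(\err) \)
  with \( d(\Phi+\psi)=0 \). Over compact subintervals of the chambers,
  \( \Phi \) is within \( O(\ep^{5/2}) \) of the domain wall structure.
  For \( \rho\le c \) it is locally within \( O(\ep) \) of the product
  structure on \( B\times M_k \).
\end{proposition}
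\begin{proof}
  We work at one wall at a time, from left to right.

  \emph{Step 1: the connection.} For each edge with punctures on the
  wall, let \( \widetilde V_e=V_e+\ep v_e \) be the harmonic function on
  the punctured \( E_e\times\bR \) with poles as in \eqref{eq:GH}, where
  \( v_e \) decays exponentially and has mean zero on each slice. It
  exists because the jump of \( V_e' \) is minus the total charge. For
  the other edges put \( v_e=0 \). Then
  \begin{equation*}
    {*}d\widetilde V_e=\partial_t\widetilde V_e\,dx_e+\ep\,dt\wedge a_e,
    \qquad a_{mn}=\partial_nv_{mn}\,dx_m-\partial_mv_{mn}\,dx_n .
  \end{equation*}
  On \( \pm t>0 \), add \( \ep\int_{\pm\infty}^ta_e\,dt \) to the
  chamber connection on \( P_e \). The curvature becomes
  \( {*}d\widetilde V_e \).

  The two connections agree at \( t=0 \). Indeed, the chamber
  connections differ by a multiple of \( d^c\log|\varsigma| \), where
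  \( \varsigma \) is the gluing section. This current and
  \( \ep\int_\bR a_e\,dt \) are both coexact, and they have the same
  differential by the Poincar\'e--Lelong formula.

  At an interior wall, this argument uses the conformal structure of
  \( E_e \) at \( s_e \), so we glue by the canonical section for that
  structure. The change is harmless. In the unit frames given by the
  canonical sections, the two connection forms of \( \mathcal O(D_e) \)
  are currents of mean zero with equal differentials. They differ by
  \( db \) for a unique function \( b \) of mean zero. This gives an
  equivariant isomorphism of bundles with connection off \( D_e \),
  which extends over \( D_e \) because it is parallel.

  We thus have an equivariant connection \( \theta \) for which
  \( \Phi(\widetilde V,\theta) \) satisfies the first equation of
  \eqref{eq:closed}. The third equation holds by the product rule.

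  \emph{Step 2: a closed form.} Let
  \( \mathcal E_i=F_j\wedge\sigma_k-F_k\wedge\sigma_j-d\gamma_i \). This
  is linear in the derivatives \( \ep\partial_mv_e \). The coefficient
  of such a derivative is a polynomial in the other five functions that
  vanishes when they all equal \( 1 \). For instance, the derivatives of
  \( v=v_{23} \) contribute to \( \mathcal E_3 \) the term
  \begin{equation*}
    \ep\,dt\wedge\Bigl(
    \partial_3v\,\widetilde V_{31}
    (1-\widetilde V_{01}\widetilde V_{02}\widetilde V_{12})\,dx_{123}
    -\partial_2v\,\widetilde V_{02}
    (1-\widetilde V_{01}\widetilde V_{31}\widetilde V_{03})\,dx_{023}
    \Bigr),
  \end{equation*}
  and the other terms follow by symmetry. As the singular tori are
  disjoint, \( \mathcal E_i=O(\ep^2\rho^{-2}e^{-c|t|}) \).

  We check the other hypotheses of Lemma~\ref{lem:Poincare}. The form
  \( \mathcal E_i \) is the product of \( dt \) with a three-form that
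  is closed on each slice \( t\ne0 \), since
  \( dx_e\wedge dx_{e'}=0 \) for edges of different colours. So it is
  closed as a current. In its pairing with a constant one-form,
  \( d\gamma_i \) contributes nothing. Neither do the products of the
  \( a_e \) with forms that are constant on slices. The only other terms
  occur at the end walls. They are multiples of
  \( \int v_{23}\,\partial_3v_{31} \) and
  \( \int v_{12}\,\partial_2v_{02} \), and they vanish because the
  functions are even in \( x_3 \) and \( x_2 \), respectively. Hence
  \( \mathcal E_i=d\gamma_i' \) with
  \( \gamma_i'=O(\ep^2\rho^{-1}e^{-c|t|}) \). By averaging we make this
  and all later primitives equivariant.

  Cut off the top-degree form \( -\sum F_i\wedge\gamma_i' \) in the
  region \( \ep/2\le\rho\le\ep \). The result is
  \( O(\ep^3\rho^{-3}e^{-c|t|}) \), and its integral \( m \) is
  \( O(\ep^3|\log\ep|) \). By Lemma~\ref{lem:Poincare} it equals
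  \( d\mu' \), where \( \mu'=O(\err) \) tends exponentially to \( 0 \)
  on the left and to a constant multiple of \( m\,dx_{0123} \) on the
  right. At an end wall \( m=0 \), because \( \iota_p \) reverses
  orientation.

  Let \( \Phi_{\rm out} \) be
  \( \Phi(\widetilde V,\theta)+\sum\theta_i\wedge\gamma_i'+\mu' \), plus
  the constant multiples of \( dx_{0123} \) produced by earlier walls.
  It is closed for \( \rho>\ep \). On each side it differs by an
  exponentially decaying closed form from the domain wall structure plus
  a constant \( O(\ep^{5/2}) \) multiple of \( dx_{0123} \). Integrate
  this difference from infinity and cut off the primitive where
  \( |t| \) is comparable to \( c/\ep \). The forms from the six walls
  then fit together.

  \emph{Step 3: comparison with a core.} Near a singular torus with edge
  \( e \), the function \( \widetilde V_e \) is \eqref{eq:GH} plus a
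  smooth \( O(\ep) \) term, and the other functions are \( 1+O(\ep) \).
  In radial gauge, \( \theta \) likewise differs by a smooth
  \( O(\ep) \) form from the connection made out of the Gibbons--Hawking
  connection and those of \( B \) and \( Q \). Let \( \Phi_{\rm GH} \)
  be the form defined by these model data. For a large fixed \( R \) we
  have \( \Phi_{\rm out}=\Phi_{\rm GH}+O(\ep) \) on
  \( R\ep\le\rho\le c \).

  Replacing the Gibbons--Hawking triple by that of \( M_k \) gives a
  \( \Spin(7) \)-form \( \Phi_k \) on the core. On the end,
  \( \Phi_k=\Phi_{\rm GH}+d\Xi \). Here \( \Xi=0 \) for \( k=1 \), and
  otherwise \( \Xi=O(\ep e^{-c\rho/\ep}) \) is obtained by integration
  from infinity. Add \( d\Xi \) to \( \Phi_{\rm out} \), with \( \Xi \)
  cut off near \( \rho=c \). We may write
  \( \Phi(\widetilde V,\theta)=b^*\Phi_{\rm GH} \) with a bundle
  automorphism \( b=1+O(\ep) \). Then
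  \( \Phi_{\rm out}+d\Xi=b^*\Phi_k+O(\err) \).

  If \( k<0 \), then \( \Phi_k \) is closed and we put
  \( \Phi_{\rm in}=\Phi_k \). If \( k=1 \), then \( d\Phi_k \) is the
  product of the \( O(\ep) \) curvature of \( Q \) with a bounded form.
  Radial integration in the fibres \( \bR^4 \) gives a closed form
  \( \Phi_{\rm in}=\Phi_k+O(\ep^2) \) on \( \rho\le2R\ep \). In either
  case
  \begin{equation*}
    \beta=\Phi_{\rm out}+d\Xi-\Phi_{\rm in}
  \end{equation*}
  is closed and \( O(\ep) \) on \( R\ep\le\rho\le2R\ep \). It remains to
  extend \( \beta \) inwards as a closed \( O(\ep) \) form.

  \emph{Step 4: the extension.} The hypersurface \( \rho=R\ep \) fibres
  over \( B \), and its fibre \( S \) is a rational homology
  three-sphere. We claim that
  \begin{equation}
    \label{eq:period}
    \int_S\beta=df\qquad\text{for a function }f=O(\ep^5)\text{ on }B.
  \end{equation}
  The term \( d\Xi \) contributes nothing, as \( \int_S\Xi \) is
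  constant. By Stokes' theorem, \( \Phi_{\rm in} \) contributes the
  differential of its integral over the region of \( M_k \) bounded by
  \( S \). That integral is a constant plus \( O(\ep^5) \).

  For \( \Phi_{\rm out} \) we first integrate over the circle. This
  gives \( \ell\,U_i\hook\Phi_{\rm out} \), with \( \ell \) comparable
  to \( \ep \). The form \( U_i\hook\Phi_{\rm out} \) does not involve
  \( \mu' \), so it is closed for all \( \rho>0 \). It is
  \( O(1+\ep/\rho) \) and differs from \( U_i\hook\Phi_{\rm GH} \) by
  \( O(\ep+\ep^2/\rho) \). Stokes' theorem therefore applies on the
  normal three-balls \( \rho\le R\ep \), and the integral over these is
  a constant plus \( O(\ep^4) \). This proves \eqref{eq:period}.

  Now multiply the metric by \( \ep^{-2} \). The hypersurface becomes a
  bundle with fixed fibre and compact structure group, with a connection
  of bounded geometry. Both \( \beta \) and \( f \) are at most
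  \( C_j\ep \) in every \( C^j \) norm. Subtract \( d(f\vol_S) \),
  suitably normalised, to make \( \int_S\beta=0 \).

  Decompose \( \beta \) by horizontal degree \( q=1,\dots,4 \). Its
  lowest component is closed on the fibres. If \( q=1 \) it has zero
  period, and if \( q=2,3 \) then \( H^{4-q}(S)=0 \). So for
  \( q\le3 \), the fibrewise operator \( d^*\Delta^{-1} \) gives a
  vertical primitive of this component. Subtracting its differential
  raises \( q \). After three steps we find that \( \beta \) is a form
  pulled back from \( B \) plus \( d\beta' \), with both forms at most
  \( C_j\ep \) in \( C^j \). Radial integration gives such a
  decomposition on the whole annulus. We extend the first summand by
  pull-back, cut off \( \beta' \), and average over the stabiliser.

  We have now built a closed four-form on \( Y_0 \) that is within
  \( O(\err) \) of the bundle of \( \Spin(7) \)-forms. Let \( \Phi \) be
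  its image under the normal projection to that bundle
  \cite[\S10.5]{Joyce:book}, and let \( \psi \) be the difference.
\end{proof}

\begin{proposition}
  \label{prop:orbifold}
  For small \( \ep \), the orbifold \( Y_0 \) has a torsion-free
  structure \( \Phi' \) with \( |\Phi'-\Phi|\le C\ep^{5/12} \). For the
  induced metric, \( \Sigma \) has a nowhere vanishing closed self-dual
  two-form.
\end{proposition}
\begin{proof}
  Multiply the metric by \( \ep^{-2} \). Take \( L=c/\ep \), let
  \( Y_* \) be the set \( \rho\le R\ep \), and let \( \varrho \) be a
  small multiple of \( \rho/\ep \). We obtain charts by unrolling the
  three circles; they have multiplicity at most \( C\varrho^3 \). By
  Proposition~\ref{prop:approx}, balls of radius \( L \) centred on
  \( Y_* \) are modelled on \( \bR^2\times T^2\times M_k \) with
  distortion \( O(\ep) \). So by Lemma~\ref{lem:models}, the orbifold is
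  \( O(\ep) \)-controlled for \( d=2 \), \( \lambda=11/6 \) and a fixed
  \( K \).

  We have \( \err\le C\ep/\varrho \). Integration gives
  \begin{equation*}
    \int_{B(y,r)}|\psi|^2\le C\ep^2r^3\quad(y\in Y_*,\ 1\le r\le L),
    \qquad\int_{Y_0}|\psi|^2\le C\ep^{-1}.
  \end{equation*}
  Hence \( \norm\psi\le C\ep^{5/12} \), and
  Proposition~\ref{prop:deform} gives \( \Phi' \) with
  \( \norm{\Phi'-\Phi}\le C\ep^{5/12} \).

  Since \( \xi \) exchanges \( x_1=0 \) and \( x_1=\frac12 \), we may
  represent \( \Sigma \) by the fixed points of \( \kappa \) over
  \( x_1=0 \). Outside the cores \( e^t,f^1,e^2,e^3 \) is an oriented
  coframe on \( \Sigma \), and
  \begin{equation*}
    \zeta_0=dx_3\wedge\theta_1
    +\widetilde V_{23}\widetilde V_{12}\widetilde V_{02}\,dt\wedge dx_2
    =\widetilde V_{31}^{-1/2}(e^3\wedge f^1+e^t\wedge e^2)
  \end{equation*}
  is self-dual for \( \Phi(\widetilde V,\theta) \). Its length is
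  bounded below, and it is invariant under \( \iota_0 \) and
  \( \iota_1 \). It is closed except at the two walls with
  \( v_{23}\ne0 \). There, in the normalised coordinates, it becomes
  closed on subtracting
  \( \ep v_{23}(V_{12}V_{02}-1)\,dt\wedge dx_2=O(\err) \).

  Near a core of the edge \( 23 \), the form is within \( O(\ep) \) of a
  member of the Gibbons--Hawking triple. We add the exponentially small
  exact term that converts this member to the corresponding form on
  \( M_k \). As \( H^2(S)=0 \), the remaining difference is exact on the
  annulus, and we cut off its primitive. Near a core of charge \( -2 \),
  the form is the sum of the closed form \( dx_3\wedge\theta_1 \) and a
  two-form on the plane factor. We add the corresponding exponentially
  small term and interpolate to the area form of the plane. Cutting off
  exponentially small exact terms in the chambers as before, we obtain a
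  closed form \( \zeta_0 \) on \( \Sigma \). Its length is bounded
  below, and its anti-self-dual part for \( \Phi \) is \( O(\err) \).

  Let \( \beta \) be its anti-self-dual part for \( \Phi' \), so that
  \( |\beta|\le C(\err+|\Phi'-\Phi|) \). The manifold \( \Sigma \) is
  \( O(\ep^{5/12}) \)-controlled for \( n=4 \), the sign \( + \),
  \( d=1 \) and \( \lambda=\frac12 \), with
  \( \Sigma_*=\Sigma\cap Y_* \). Indeed, at the cores of the edge
  \( 23 \) we use Lemma~\ref{lem:models}(ii), and at those of charge
  \( -2 \) we use Lemma~\ref{lem:models}(i) in the \( x_3 \) direction.

  Let \( \mathcal B \) be the image of a chart of \( Y_0 \) centred on
  \( \Sigma \), and \( \mathcal B' \) the image of its inner half. Then
  \eqref{eq:local} gives
  \begin{equation*}
    \int_{\Sigma\cap\mathcal B'}|\beta|^2
    \le C\varrho^3\err^2+C\varrho^{-2}\int_{\mathcal B}|\Phi'-\Phi|^2
    \le C\ep^{5/6}.
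  \end{equation*}
  For \( y\in\Sigma_* \) and \( r\le L \), the part of
  \( \Sigma\cap B(y,r) \) where \( \varrho \) is comparable to
  \( 2^j \) is covered by \( Cr2^{-j} \) such sets. So
  \( \int_{\Sigma\cap B(y,r)}|\beta|^2\le Cr\ep^{5/6} \). On the part of
  \( \Sigma \) where \( \varrho \) is comparable to \( L \), summing the
  first inequality gives a total of at most \( C\ep^{5/6} \). Therefore
  \( \norm\beta\le C(L^{1/2}\ep^{5/6})^{1/2}\le C\ep^{1/6} \) on
  \( \Sigma \).

  The form \( \zeta_0-\beta+T\beta \) is closed and self-dual. By
  Proposition~\ref{prop:linear} it vanishes nowhere.
\end{proof}

We can now state the main result. In it we multiply lengths by
\( \ep \), so that \( T^4 \) has size \( \ep \) and the fibres \( T^3 \)
have size \( \ep^2 \). In the variables \( s \), \( \ep x \) and
\( \ep\theta \), the rescaled domain wall structure of a chamber is
locally independent of \( \ep \).

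\begin{theorem}
  \label{thm:main}
  Let the functions \( V_e \) be as in \eqref{eq:slopes}. There is a
  compact simply-connected eight-manifold \( Y \) that carries, for all
  small \( \ep>0 \), a torsion-free \( \Spin(7) \)-structure
  \( \Phi_\ep \) with the following properties.
  \begin{enumerate}
  \item The holonomy of \( \Phi_\ep \) is equal to \( \Spin(7) \).
  \item As \( \ep\to0 \), the metrics converge in the Gromov--Hausdorff
    sense to \( [0,1] \) with the metric \( \prod_eV_e(s)\,ds^2 \).
  \item Let \( J \) be a compact interval in a chamber, and
    \( \mathcal X \) the nilmanifold of that chamber. Then \( Y \)
    contains the complement in \( (\mathcal X/\Gamma)\times J \) of the
    \( \ep^3 \)-neighbourhood of the singular set. There \( \Phi_\ep \)
    differs from the \( T^3 \)-invariant domain wall structure by at
    most \( C\ep^{5/12} \). For the chamber \( (s_{02},s_{31}) \), that
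    structure has restricted holonomy \( \Spin(7) \).
  \item After lengths are multiplied by \( \ep^{-2} \), the products
    \( \bR^2\times T^2\times M_k \) occur as pointed limits. Here
    \( k=-4 \) at \( s=0 \), \( k=1 \) at each interior wall, and
    \( k=-2 \) at \( s=1 \).
  \end{enumerate}
\end{theorem}
\begin{proof}
  First consider the orbifolds of Proposition~\ref{prop:orbifold}. Pull
  \( \ep^4\Phi' \) back to \( N\times J \), for an interval \( J \) in
  the chamber \( (s_{02},s_{31}) \). These forms converge uniformly to a
  domain wall structure as in Proposition~\ref{prop:hol}. The metrics
  are Ricci-flat, so they converge smoothly in harmonic coordinates
  \cite{Anderson}. If they had two independent parallel spinors on a
  fixed ball along a sequence \( \ep\to0 \), then so would the limit.
  Hence, for small \( \ep \), the regular part of \( Y_0 \) has
  restricted holonomy \( \Spin(7) \). By analyticity, so does every ball
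  in it.

  Fix such an \( \ep \) and apply Proposition~\ref{prop:A1}. The same
  limiting argument, on a ball disjoint from \( \Sigma \), shows that
  \( \Phi_\tau \) has holonomy \( \Spin(7) \) for small \( \tau \). In
  particular, \( Y \) is simply-connected
  \cite[Theorem 10.6.8]{Joyce:book}. Its diffeomorphism type does not
  depend on \( \ep \), since the forms \( \zeta \) are homotopic.

  Put \( \Phi_\ep=\ep^4\Phi_\tau \), with \( \tau \) sufficiently small
  in terms of \( \ep \). Assertions (ii)--(iv) then follow from
  \eqref{eq:coframe} and Propositions~\ref{prop:hol}, \ref{prop:approx}
  and~\ref{prop:orbifold}.
\end{proof}

\section{Examples}

\begin{example}[Necks with full holonomy]
  Take any domain wall structure with \( V_{23},V_{31} \) strictly
  increasing, \( V_{12},V_{02} \) strictly decreasing and
  \( V_{01},V_{03} \) constant. Let \( J \) be a compact interval on
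  which all six functions are positive. After a homothety and a
  translation, we may assume that they are positive on \( [0,1] \) and
  that \( J\subset(0,1) \). By \eqref{eq:coframe}, multiplying the
  \( V_e \) by constants changes the local geometry only by a homothety.
  So we may normalise the slopes as in \eqref{eq:slopes}, and the group
  \( N \) has structure equations
  \begin{equation*}
    d\theta_1=8\,dx_{23},\qquad d\theta_2=8\,dx_{31}-2\,dx_{02},\qquad
    d\theta_3=-2\,dx_{12}.
  \end{equation*}
  Place \( s_{12},s_{02} \) to the left of \( J \) and
  \( s_{31},s_{23} \) to the right. Theorem~\ref{thm:main} shows that
  each of these metrics, over every such \( J \), is a limit of necks in
  one compact manifold with holonomy \( \Spin(7) \).
\end{example}

\begin{remark}
  These necks belong to the enlarged family of \cite{CH}. The original
  \( \Spin(7) \)-metric of \cite{GLPS} behaves differently. A closed
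  hypersurface in a simply-connected manifold separates it, so by
  Theorem~\ref{thm:nocap} no compact manifold with holonomy
  \( \Spin(7) \) contains even one slice close to that metric. We do not
  know whether some finite quotient of it admits a smooth cap.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{Anderson} M.~T. Anderson, \emph{Convergence and rigidity of
  manifolds under Ricci curvature bounds}, Invent. Math. \textbf{102}
  (1990), 429--445.
\bibitem{AH} M.~Atiyah and N.~Hitchin, \emph{The geometry and dynamics
  of magnetic monopoles}, Princeton University Press, 1988.
\bibitem{Cavalleri} N.~Cavalleri, \emph{Complete non-compact
  Spin(7)-manifolds from \( T^2 \)-bundles over AC Calabi Yau
  manifolds}, arXiv:2407.19486.
\bibitem{CH} N.~Chaemjumrus and C.~M. Hull, \emph{Special holonomy
  manifolds, domain walls, intersecting branes and T-folds},
  arXiv:1908.04623.
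\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite
  propagation speed, kernel estimates for functions of the Laplace
  operator, and the geometry of complete Riemannian manifolds},
  J. Differential Geom. \textbf{17} (1982), 15--53.
\bibitem{Foscolo:K3} L.~Foscolo, \emph{ALF gravitational instantons and
  collapsing Ricci-flat metrics on the K3 surface}, J. Differential
  Geom. \textbf{112} (2019), 79--120.
\bibitem{Foscolo:Spin7} L.~Foscolo, \emph{Complete noncompact Spin(7)
  manifolds from self-dual Einstein 4-orbifolds}, Geom. Topol.
  \textbf{25} (2021), 339--408.
\bibitem{FHN} L.~Foscolo, M.~Haskins and J.~Nordstr\"om, \emph{Complete
  noncompact \( G_2 \)-manifolds from asymptotically conical Calabi--Yau
  3-folds}, Duke Math. J. \textbf{170} (2021), 3323--3416.
\bibitem{Fowdar} U.~Fowdar, \emph{Spin(7) metrics from K\"ahler
  geometry}, arXiv:2002.03449.
\bibitem{GLPS} G.~W. Gibbons, H.~L\"u, C.~N. Pope and K.~S. Stelle,
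  \emph{Supersymmetric domain walls from metrics of special holonomy},
  Nuclear Phys. B \textbf{623} (2002), 3--46.
\bibitem{HSVZ} H.-J. Hein, S.~Sun, J.~Viaclovsky and R.~Zhang,
  \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3
  surface}, J. Amer. Math. Soc. \textbf{35} (2022), 123--209.
\bibitem{HMZ} O.~Hijazi, S.~Montiel and X.~Zhang, \emph{Dirac operator
  on embedded hypersurfaces}, Math. Res. Lett. \textbf{8} (2001),
  195--208.
\bibitem{Joyce} D.~D. Joyce, \emph{Compact 8-manifolds with holonomy
  Spin(7)}, Invent. Math. \textbf{123} (1996), 507--552.
\bibitem{Joyce:book} D.~D. Joyce, \emph{Compact manifolds with special
  holonomy}, Oxford University Press, 2000.
\bibitem{JK} D.~Joyce and S.~Karigiannis, \emph{A new construction of
  compact torsion-free \( G_2 \)-manifolds by gluing families of
  Eguchi--Hanson spaces}, arXiv:1707.09325.
\bibitem{LS} P.~Li and R.~Schoen, \emph{\( L^p \) and mean value
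  properties of subharmonic functions on Riemannian manifolds}, Acta
  Math. \textbf{153} (1984), 279--301.
\bibitem{Li} Y.~Li, \emph{Iterated collapsing phenomenon on
  \( G_2 \)-manifolds}, arXiv:2011.11168.
\bibitem{Madsen} T.~B. Madsen, \emph{Spin(7)-manifolds with three-torus
  symmetry}, J. Geom. Phys. \textbf{61} (2011), 2285--2292.
\bibitem{Majewski} V.~F. Majewski, \emph{Spin(7)-orbifold resolutions},
  preprint, 2025.
\bibitem{SS} B.~J. Schroers and M.~A. Singer, \emph{\( D_k \)
  gravitational instantons as superpositions of Atiyah--Hitchin and
  Taub--NUT geometries}, arXiv:2004.02759.
\bibitem{Sen} A.~Sen, \emph{A note on enhanced gauge symmetries in M-
  and string theory}, J. High Energy Phys. \textbf{09} (1997), 001.
\bibitem{SZ} S.~Sun and R.~Zhang, \emph{Complex structure degenerations
  and collapsing of Calabi--Yau metrics}, arXiv:1906.03368.
\bibitem{TY} G.~Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds
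  with zero Ricci curvature.~I}, J. Amer. Math. Soc. \textbf{3} (1990),
  579--609.
\bibitem{Wang} M.~Y. Wang, \emph{Parallel spinors and parallel forms},
  Ann. Global Anal. Geom. \textbf{7} (1989), 59--68.
\end{thebibliography}

\end{document}
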